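# Soliton resolution for the defocusing mKdV equation and the asymptotic stability of multi-kinks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider solutions of the defocusing modified Korteweg–de Vries equation (mKdV) that differ from a nonzero constant, or from a kink, by an arbitrary element of $H^s(\mathbb R)$, $0\le s\le1$. Every such solution splits as $t\to\infty$, in the norm of $H^s(\mathbb R)$, into at most one kink, a finite or infinite train of Gardner solitons, and a phase-modified Airy wave of explicit amplitude. No smallness, spatial decay or spectral condition is assumed. In particular, even and odd multi-kinks are asymptotically stable on the whole line. The same decomposition is proved for every solution of KdV in $H^\sigma(\mathbb R)$, $-1\le\sigma\le0$.

## 1. Introduction and main results

This paper concerns the large-time behavior of real solutions of the defocusing mKdV equation
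$$u_t+(u_{xx}-u^3)_x=0,\qquad |u|\to\sqrt c>0\ \text{ as }|x|\to\infty.\tag{1.1}$$
The substitution $u=\sqrt c\,w(\lambda^3t,\lambda(x+3ct))$, with $\lambda=\sqrt{c/2}$, turns it into
$$w_t+w_{xxx}-6(w^2-1)w_x=0.\tag{1.2}$$
Changing the sign of $w$ if necessary, we assume that the limit at $-\infty$ is $1$. This leaves the *even class* $1+H^s$ and the *odd class* $K+H^s$, where $K=-\tanh$. The case $s=1$ is the energy space.

The odd class contains the *kink* $K(x-4t)$. In the even class, $v=w-1$ solves the *Gardner equation*
$$v_t+v_{xxx}-6(v^2+2v)v_x=0.\tag{1.3}$$
Its solitons are $-Q_\kappa(x-4\kappa^2t)$, $0<\kappa<1$, where
$$Q_\kappa(x)=\frac{2\kappa^2}{1+\sqrt{1-\kappa^2}\cosh2\kappa x},\qquad \mathcal E(\kappa):=\int_{\mathbb R} Q_\kappa^2=\int_0^\kappa\frac{4y^2\,dy}{1-y^2}.\tag{1.4}$$
The *Miura map* $\mathcal M(w)=w_x+w^2-1$ sends solutions of (1.2) to solutions of the KdV equation
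$$q_t+q_{xxx}-6qq_x=0,\tag{1.5}$$
whose solitons have profiles $q_\kappa=-2\kappa^2\operatorname{sech}^2\kappa x$. The even and odd *multi-kinks* of Grosse [Gr] are mapped to KdV multisolitons [GSS].

Stability of the kink in $H^1$ is due to Zhidkov [Z] and Merle–Vega [MV]. Muñoz [Mu] proved that even and odd multi-kinks are $H^1$-stable. For small perturbations of even multi-kinks he also proved convergence on a half-line $x>\varepsilon t$. At lower regularity, Buckmaster and Koch [BK] obtained stability and half-line asymptotic stability of the kink in $L^2$. Killip and Vişan [KV2] obtained orbital stability of KdV multisolitons in $H^{-1}$. These results are perturbative, and they do not describe the remainder on the whole line.

Large data have been treated by inverse scattering, under decay assumptions. For KdV see [ES, GT]. For (1.2), Zhang, Xu and Fan [ZXF] obtain the resolution into solitons, inside the soliton cone, for odd data in the weighted space $H^{4,4}$.

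There has been recent progress on two other equations. For Benjamin–Ono, soliton resolution was proved for decaying data in [GGM] and for infinite-order multisolitons in [GG], and asymptotic stability of multisolitons in $L^2$ was proved in [BKV]. For the defocusing cubic NLS on zero background, which has no solitons, X. Chen [C] obtained strong $L^2$ asymptotics for all $L^2$ data, with an amplitude given by the transmission coefficient and a data-dependent phase. That theorem is the closest precedent for the radiation term below.

To state our results we need some spectral quantities. For $q\in H^{-1}$, let $\mathcal L_q=-\partial_x^2+q$. For $\operatorname{Im}z>0$, let $f_\pm$ be the solutions of $\mathcal L_qf=zf$ that are square integrable at $\pm\infty$, and put $m_\pm(z)=\pm f_\pm'(0)/f_\pm(0)$. When $q$ is a distribution, $f'$ is replaced by a quasi-derivative. The *transmission probability* is the even function given for a.e. $k>0$ by
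$$\tau(k)=\frac{4\operatorname{Im}m_+\operatorname{Im}m_-}{|m_++m_-|^2}\Big|_{z=k^2+i0}.\tag{1.6}$$
It does not depend on the choice of quasi-derivative. For decaying $q$ it is the squared modulus of the transmission coefficient.

**Definition 1.1** (Radiation). A *radiation term* is a function $\rho(t,x)$ whose unitary Fourier transform in $x$ has the form
$$\widehat\rho(t,\xi)=\phi(\xi)\,e^{i(t\xi^3+\Theta(t,\xi))}.$$
The *amplitude* $\phi\ge0$ is even. The phase $\Theta$ is real, odd and smooth in $\xi\ne0$. For each $j\ge1$, $t^{-j/2}\partial_\xi^j\Theta\to0$ as $t\to+\infty$, locally uniformly in $\xi\neq0$.

Below, $N\in\{0,1,\dots,\infty\}$, and $\lim_{J\to N}$ means evaluation at $J=N$ when $N$ is finite. Solutions with rough data are defined in Section 2.

**Theorem 1.2** (Soliton resolution for mKdV). *Let $0\le s\le1$, and let $w$ solve (1.2) with $w_0\in1+H^s$ or $w_0\in K+H^s$. Let $-\kappa_1^2<-\kappa_2^2<\cdots$ be the $N$ eigenvalues of $\mathcal L_{\mathcal M(w_0)}$ in $(-1,0)$, and let $\tau$ be its transmission probability. Put $\kappa_0=1$.*

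*There are positions $x_j(t)=4\kappa_j^2t+o(\sqrt t)$ and a radiation term $\rho(t)\in H^s$ such that*
$$\lim_{J\to N}\ \limsup_{t\to+\infty}\Big\|w(t)-\mathcal K(t)+\sum_{j=1}^JQ_{\kappa_j}(\cdot-x_j(t))-\rho(t)\Big\|_{H^s(\mathbb R)}=0.\tag{1.7}$$
*Here $\mathcal K=1$ in the even class and $\mathcal K(t)=K(\cdot-x_0(t))$ in the odd class. The amplitude of $\rho$ is given by*
$$\phi(\xi)^2=\frac{\xi^2}{2\pi(\xi^2+4)}\log\frac1{\tau(\xi/2)}.\tag{1.8}$$

*Proof.* See Section 4.

In the energy space this gives the following strengthening of the asymptotic stability theorem of [Mu].

**Corollary 1.3** (Asymptotic stability of multi-kinks). *Let $s=1$ and $r_J=w-\mathcal K+\sum_{j=1}^JQ_{\kappa_j}(\cdot-x_j)$. Then*
$$\lim_{J\to N}\limsup_{t\to+\infty}\big(\|r_J(t)\|_{L^\infty(\mathbb R)}+\|r_J(t)\|_{H^1(x>0)}\big)=0.\tag{1.9}$$
*Moreover, let $w^0$ be an even or odd multi-kink with parameters $\kappa^0_1>\dots>\kappa^0_n$, and let $\delta>0$. If $\|w_0-w^0(0)\|_{H^1}$ is small enough, then $N\geq n$ and*
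$$\sum_{j=1}^n|\kappa_j-\kappa_j^0|+\sum_{j>n}\kappa_j^3+\|\rho\|_{H^1}^2<\delta.$$

The corresponding result for KdV is needed in the proof.

**Theorem 1.4** (Soliton resolution for KdV). *Let $-1\le\sigma\le0$, and let $q$ solve (1.5) with $q_0\in H^\sigma$. Let $-\kappa_j^2$ be the $N$ negative eigenvalues of $\mathcal L_{q_0}$. There are positions $x_j(t)=4\kappa_j^2t+o(\sqrt t)$ and a radiation term $\tilde\rho(t)\in H^\sigma$, with squared amplitude $-\frac{\xi^2}{2\pi}\log\tau(\xi/2)$, such that*
$$\lim_{J\to N}\ \limsup_{t\to+\infty}\Big\|q(t)-\sum_{j=1}^Jq_{\kappa_j}(\cdot-x_j(t))-\tilde\rho(t)\Big\|_{H^\sigma(\mathbb R)}=0.\tag{1.10}$$

Both theorems are deduced from the following case.

**Theorem 1.5** (The Gardner equation in $L^2$). *Theorem 1.2 holds for $s=0$ and $w_0=1+v_0$, $v_0\in L^2$, with*
$$x_j(t)=4\kappa_j^2t-\frac1{\kappa_j^2}\int_0^{4\kappa_j^2t}v_0(x)\,dx+O(t^{1/3}).\tag{1.11}$$

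*Proof.* See Section 3.

**Remarks.**

1. The symmetry $(t,x)\mapsto(-t,-x)$ gives the corresponding statements as $t\to-\infty$.

2. The space $H^{-1}$ is the largest Sobolev space in which (1.5) is well posed [KV1, Mo]. By (1.11), the error $o(\sqrt t)$ cannot be replaced by $O(t^{1/2-\varepsilon})$. The phase $\Theta$ cannot be dropped, since a logarithmic correction is present even for Schwartz data [GT].

3. The operator $\mathcal L_q$ may have embedded eigenvalues or singular continuous spectrum. Neither produces a further term in (1.7) or (1.10).

4. We do not compute $\Theta$, and we obtain no rate of convergence. The proof uses integrability, so it does not apply to the non-integrable equations also studied in [Mu].

### Idea of the proofs

A trace formula writes the conserved mass $\int v^2$ as $\sum\mathcal E(\kappa_j)$ plus an integral of $\log(1/\tau)$. We locate each of these contributions in space. The eigenvalue $-\kappa_j^2$ forces a mass of at least $\mathcal E(\kappa_j)$ near $x=4\kappa_j^2t$. Almost every $k>0$ forces a definite mass density on windows of length $\sqrt t$ around $x=-12k^2t$. These lower bounds add up to the total mass, so all of them are equalities, and the cases of equality determine the solution. A similar mass count is used for Benjamin–Ono in [GG].

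The main step is the second lower bound. We magnify the space-time transfer matrix at scale $t^{-1/2}$ around a point $k$ where the Jost functions have nontangential limits, and show that every limit solves Weber's equation. Magnifying transfer matrices at such points is an idea of Eichinger, Lukić and Simanek [ELS]. Weber's equation is the classical local model for decaying data [I, DZ]. The trace formula is a version of the sum rules of Deift–Killip [DK] and Killip–Simon [KS]; see also [KKL].

## 2. Preliminaries

Throughout, $\|\cdot\|$ is the $L^2(\mathbb R)$ norm, $\mathbb C_+$ is the open upper half-plane, and $\sigma_1,\sigma_3$ are the Pauli matrices. The first two lemmas are proved in Appendix B.

**Lemma 2.1** (Inversion of the Miura map). *Let $\mathcal K$ be $1$ or a translate of $K$. Let $w,\tilde w\in\mathcal K+L^2$ with $\|\tilde w-\mathcal K\|\le R$, and put $g=\mathcal M(w)-\mathcal M(\tilde w)$. If $\|g\|_{H^{-1}}\le\varepsilon(R)$, then $\|w-\tilde w\|\le C(R)\|g\|_{H^{-1}}$. Moreover, every small element of $H^{-1}$ lies in $\mathcal M(1+L^2)$.*

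**Lemma 2.2** (Stationary phase). *Let $\rho$ be a radiation term with $\phi\in L^2$. Define $\mathcal A(-12k^2)=\phi(2k)/\sqrt{3k}$ for $k>0$, and $\mathcal A=0$ on $[0,\infty)$. Put $\Phi(t,x)=-2|x|^{3/2}/(3\sqrt{3t})$. Then*
$$\rho(t,x)=t^{-1/2}\mathcal A(x/t)\cos\Big(\Phi+\Theta\big(t,\sqrt{|x|/3t}\big)+\frac\pi4\Big)+o_{L^2}(1).\tag{2.1}$$
*If $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$, then $\|\rho(t)\|_{L^\infty}\to0$.*

### The Cauchy problem

By [KV1], the KdV flow extends from Schwartz data to a jointly continuous map $\mathbb R\times H^{-1}\to H^{-1}$. Equation (1.2) has global smooth solutions in both classes [MV]. Equation (1.3) preserves the Schwartz class [Ka] and conserves $\|v\|$.

In the odd class we use an estimate of the type found in [BK]. Let $r=w-K(x-4t)$ and $\chi=2-K(x-4t)$. Integration by parts gives
$$\frac d{dt}\int\chi r^2\le\int\chi_x\big(-3r_x^2-3r^4+C|r|^3\big)+C\int r^2\le C\int \chi r^2 .$$

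In both classes the $L^2$ distance to the background is therefore bounded on bounded intervals of positive time. By Lemma 2.1, the flow of (1.2) extends continuously to $1+L^2$ and $K+L^2$, and $\mathcal M(w(t))$ is the KdV solution. For (1.3) see also [KKL]. For $s=1$ these are the usual solutions.

### The spectral problem

Let $v\in L^2$, $q=\mathcal M(1+v)$ and $k\ne0$. Put $p=f'-vf$ and $F=\frac12\big(f+\frac p{ik},\,f-\frac p{ik}\big)^T$. Then $\mathcal L_qf=k^2f$ is equivalent to
$$F'=\big(ik\sigma_3+v\mathcal B(k)\big)F,\qquad \mathcal B=\begin{pmatrix}1/ik&\beta_+\\ \beta_-&-1/ik\end{pmatrix},\qquad\beta_\pm=1\pm\frac1{ik}.\tag{2.2}$$
We call a matrix function $T$ *$\sigma_1$-real* if $\overline{T(\bar k)}=\sigma_1T(k)\sigma_1$. The transfer matrices of (2.2) are $\sigma_1$-real and have determinant one. For real $k$, any such matrix preserves $|F_1|^2-|F_2|^2$.

Let $k\in\mathbb C_+$ and $\omega(x)=kx-k^{-1}\int_0^xv$. We look for *Jost solutions* $e^{i\omega}(a_+,b_+)^T$ and $e^{-i\omega}(b_-,a_-)^T$ with $(a_\pm,b_\pm)\to(1,0)$ as $x\to\pm\infty$. For the first one, the equations are
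$$a_+(x)=1-\beta_+\int_x^\infty vb_+,\qquad b_+(x)=-\beta_-\int_x^\infty e^{2i(\omega(y)-\omega(x))}v(y)a_+(y)\,dy.\tag{2.3}$$
By Cauchy–Schwarz, the exponential is bounded by $Ce^{-(y-x)\operatorname{Im}k}$. Eliminating $b_+$ gives a Volterra equation whose kernel is dominated by the integrable function $C|v|\,(|v|*e^{-|\cdot|\operatorname{Im}k})$. The second Jost solution is treated in the same way.

It follows that
$$M(x,k)=\begin{pmatrix}a_+&b_-\\ b_+&a_-\end{pmatrix}$$
is analytic in $k\in\mathbb C_+$, bounded in terms of $\|v\|$, and continuous in $v\in L^2$. The last two properties hold uniformly in $x$ and locally uniformly in $k$.

The function $a(k)=\det M=a_+(-\infty,k)$ does not depend on $x$. Also, $a_+(x,\cdot)$ and $a_-(x,\cdot)$ are the functions $a$ of the potentials $v1_{(x,\infty)}$ and $v1_{(-\infty,x)}$. From $\beta_+(i)=0$, and from one iteration of (2.3), we get
$$a(i)=1,\qquad \lim_{\eta\to\infty}2\eta\,(a(i\eta)-1)=\|v\|^2.\tag{2.4}$$
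The zeros of $a$ are the $k$ for which $k^2$ is an eigenvalue. Since $\mathcal L_q+1=(\partial+1+v)(-\partial+1+v)\ge0$, they are the points $i\kappa_j$, with $0<\kappa_j<1$.

For $k$ in the open first quadrant, the identity $\operatorname{Im}(\bar fp)'=-\operatorname{Im}(k^2)|f|^2$ shows that the Weyl functions $m_\pm=\pm p/f$ have positive imaginary part. Hence $a_\pm\neq0$, and
$$s_\pm:=\frac{b_\pm}{a_\pm}=\frac{ik-m_\pm}{ik+m_\pm},\qquad|s_\pm|\le\tan\Big(\frac\pi4+\frac{\arg k}2\Big),\tag{2.5}$$
$$\frac a{a_+a_-}=1-s_+s_-=\frac{2ik(m_++m_-)}{(ik+m_+)(ik+m_-)}.\tag{2.6}$$

**Lemma 2.3** (Trace formula). *Let $v\in L^2$.*

(i) *The zeros of $a$ are simple.*

(ii) *For each $k_0>0$ there is a nonnegative harmonic function $h$ on $\mathbb C_+$ such that*
$$\big|\log|a(k)|-h(k)\big|\le C(k_0)\|v\|^2\operatorname{Im}k\quad\text{for }k\in\mathbb C_+,\ |k-k_0|<k_0/4.\tag{2.7}$$

(iii) *At a.e. $k>0$, the matrix $M(0,\cdot)$ has a nontangential limit. The limit satisfies $|a_\pm|^2-|b_\pm|^2=1$ and $|a|^{-2}=\tau$.*

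(iv) *One has*
$$\|v\|^2=\sum_j\mathcal E(\kappa_j)+\frac4\pi\int_0^\infty\frac{k^2}{1+k^2}\log|a(k)|\,dk.\tag{2.8}$$

The proof is in Appendix A. We write $M(t,x,k)$ for the matrix built from a solution $v(t)$ of (1.3).

**Lemma 2.4** (Time evolution). *Let $v$ be a Schwartz solution of (1.3), and put*
$$\Gamma(t,x)=\int_x^\infty v(t)-\int_0^\infty v(0),\qquad\theta=kx+4k^3t+\Gamma/k .$$
*There is a $\sigma_1$-real matrix $T(t,x,k)$ of determinant one, analytic in $k\ne0$ and solving (2.2) in $x$, such that*
$$M(t,x,k)e^{i\theta\sigma_3}=T(t,x,k)M(0,0,k),\qquad k\in\mathbb C_+.\tag{2.9}$$
*Moreover, with $C$ depending only on $\|v\|$,*
$$\Big|\Gamma(t,x)+\int_0^xv(0)\Big|\le Ct^{1/3}\qquad(t\ge1,\ x\in\mathbb R).\tag{2.10}$$

*Proof.* The Lax pair of (1.5) is $\mathcal L_qf=k^2f$, $f_t=(2q+4k^2)f_x-q_xf$. Its transfer matrix from $(0,0)$ to $(t,x)$ is entire in $k$, real for real $k$, and has determinant one. Let $T$ be this matrix in the coordinates $F$.

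The classical Jost solutions $f_\pm\sim e^{\pm ikx}$, multiplied by $e^{\pm4ik^3t}$, solve both equations. In the coordinates $F$, $f_+$ is $\exp(ikx+\frac ik\int_x^\infty v)(a_+,b_+)^T$ and $f_-$ is $\exp(-ikx+\frac ik\int_{-\infty}^xv)(b_-,a_-)^T$. Since $\int v$ is conserved, (2.9) follows.

For (2.10), let $\chi$ increase from $0$ to $1$ on $[x,x+\lambda]$, with $\lambda=t^{2/3}$ and $|\chi^{(j)}|\le C\lambda^{-j}$. Then
$$\frac d{dt}\int\chi v=\int\chi'''v-\chi'(2v^3+6v^2),\qquad\frac d{dt}\int\chi v^2=\int\chi'''v^2-\chi'(3v_x^2+3v^4+8v^3).$$
Since $|v|^3\le3v^4+8v^3+7v^2$, the second identity gives $\int_0^t\!\int\chi'|v|^3\le C(1+t/\lambda)$. The first then shows that $\int\chi v$ changes by $O(t^{1/3})$ over $[0,t]$. Replacing $\chi$ by $1_{(x,\infty)}$ costs $O(\lambda^{1/2})=O(t^{1/3})$. ∎

In particular $a(k)$ is conserved. By continuity, this remains true for $L^2$ solutions.

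## 3. Proof of Theorem 1.5

Fix $v_0\in L^2$. Let $\mathcal A$ be associated with the amplitude (1.8) as in Lemma 2.2. By Lemma 2.3,
$$\mathcal A(-12k^2)^2=\frac{k\log|a(k)|}{3\pi(1+k^2)},\qquad\|v(t)\|^2=\sum_j\mathcal E(\kappa_j)+\frac12\int_{-\infty}^0\mathcal A^2.\tag{3.1}$$

### The solitons

**Lemma 3.1** (Mass of one eigenvalue). *If $V\in L^2$ and $\mathcal L_{\mathcal M(1+V)}$ has the eigenvalue $-\kappa^2$, then $\|V\|^2\ge\mathcal E(\kappa)$. Equality holds only for translates of $-Q_\kappa$.*

*Proof.* For a real eigenfunction, $Y=p/f$ tends to $\pm\kappa$ as $x\to\mp\infty$, and
$$Y'=\kappa^2-Y^2+2V(1-Y).$$
Hence $(1-Y)'=1-\kappa^2-(1+Y+2V)(1-Y)$. Starting from $-\infty$, we therefore have $Y<1$ as long as $Y$ is finite. Let $x_1\le+\infty$ be the first point where $Y=-\kappa$, and put $g=(\kappa^2-Y^2)/(1-Y)$. Then $V^2=(V+g)^2-gY'/(1-Y)$, so
$$\int_{-\infty}^{x_1}V^2=\int_{-\infty}^{x_1}(V+g)^2+\int_{-\kappa}^\kappa\frac{\kappa^2-Y^2}{(1-Y)^2}\,dY .$$
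The last integral is $\mathcal E(\kappa)$.

Equality forces $V=-g$, that is, $Y'=Y^2-\kappa^2$. Then $Y=-\kappa\tanh\kappa(x-x_*)$ and $x_1=+\infty$, and $-g$ is a translate of $-Q_\kappa$. ∎

**Proposition 3.2** (Location of the solitons). *For each $j$ there is $z_j(t)$, of the form (1.11), such that the interval $Z_j(t)=\{|x-z_j(t)|<\sqrt t\}$ satisfies*
$$\liminf_{t\to\infty}\int_{Z_j(t)}v^2\ge\mathcal E(\kappa_j).$$
*If this integral tends to $\mathcal E(\kappa_j)$, then $\|v(t)+Q_{\kappa_j}(\cdot-x_j(t))\|_{L^2(Z_j(t))}\to0$ for some $x_j=z_j+O(1)$.*

*Proof.* Let $\kappa=\kappa_j$. The columns of $M(t,x,i\kappa)$ are nonzero and satisfy $M_1=\gamma(t,x)M_2$. Apply (2.9) and (2.10) to Schwartz approximations of $v$, at their zeros tending to $i\kappa$, and pass to the limit. This gives, uniformly in $x$,
$$\log|\gamma(t,x)|=2\kappa(x-4\kappa^2t)+\frac2\kappa\int_0^xv_0+O(t^{1/3}).$$
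Choose $z=z_j(t)$ with $|\gamma(t,z)|=1$. Cauchy–Schwarz gives first $z=4\kappa^2t+O(\sqrt t)$, and then (1.11). The integral in (1.11) is $o(\sqrt t)$ because $v_0\in L^2$.

The matrix $\partial_kM(t,z,i\kappa)$ is bounded, and $\partial_k\det M=a'(i\kappa)\ne0$. So $|M_1(t,z)|=|M_2(t,z)|$ is bounded below, uniformly in $t$. The solution
$$F(x)=e^{i(\omega(x)-\omega(z))}M_1(t,x)=\gamma(t,z)e^{-i(\omega(x)-\omega(z))}M_2(t,x)$$
therefore satisfies $|F(z)|\ge C^{-1}$ and $|F(x)|\le Ce^{-\kappa|x-z|/2}$.

Suppose $v(t_n,z(t_n)+\cdot)\rightharpoonup V$ with $t_n\to\infty$. Along a subsequence, the translated solutions $F$ converge locally uniformly. The limit is a nonzero, exponentially decaying solution of (2.2) with potential $V$. Lemma 3.1 gives the lower bound.

If the integral tends to $\mathcal E(\kappa)$, the translates of $v1_{Z_j}$ converge strongly, and $V$ is a translate of $-Q_\kappa$. Thus these translates form a precompact family as $t\to\infty$, all of whose limit points are solitons. This proves the last claim. ∎

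### The radiation

For $L>0$ and $y<0$, let $I_t(y)=\{|x-yt|<L\sqrt t\}$, and put
$$e_t(y)=\frac{\sqrt t}{2L}\int_{I_t(y)}v^2\,dx,\qquad d_t(y)=\min_{\vartheta\in[0,2\pi]}\frac{\sqrt t}{2L}\int_{I_t(y)}\big|v-t^{-1/2}\mathcal A(y)\cos(\Phi+\vartheta)\big|^2dx.$$

**Proposition 3.3** (Location of the radiation). *For a.e. $y<0$,*
$$\liminf_{t\to\infty}e_t(y)\ge\tfrac12\mathcal A(y)^2.$$
*If $e_{t_n}(y)\to\frac12\mathcal A(y)^2$ along a sequence $t_n\to\infty$, then $d_{t_n}(y)\to0$.*

*Proof.* Let $y=-12k_0^2$, where $k_0$ is as in Lemma 2.3(iii) for $v_0$. Let $M_*$ be the nontangential limit of $M(0,0,\cdot)$ at $k_0$. It suffices to consider a sequence $t=t_n\to\infty$ along which $e_t(y)$ is bounded, and we may pass to subsequences.

**1. Rescaling.** Put
$$\ell=\sqrt{24k_0t},\qquad x=yt+\ell X,\qquad k=k_0+\zeta/\ell,\qquad V_n(X)=\ell\,v(t,x).$$
The window becomes $I=(-R,R)$ with $R=L/\sqrt{24k_0}$, and $e_t(y)$ is the mean of $V_n^2/(24k_0)$ over $I$. We may assume that
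$$V_n\rightharpoonup V,\qquad V_ne^{-2ik_0\ell X}\rightharpoonup U\qquad\text{in }L^2(I).$$

For each $n$, replace $v$ by a Schwartz solution that is within $1/t_n$ of it in $L^2$ at times $0$ and $t_n$. This changes neither $V$ nor $U$. If the approximations are close enough, then $M(0,0,k)\to M_*$ locally uniformly in $\zeta\in\mathbb C_+$.

By (2.10), $\Gamma(t,yt)=o(\ell)$. Also $\Gamma(t,x)=\Gamma(t,yt)-\int_0^XV_n$. With the real number $\theta_n=\theta(t,yt,k_0)$, we obtain, locally uniformly in $\zeta$,
$$\theta(t,x,k)-\theta_n-k_0\ell X\ \longrightarrow\ \Omega:=\frac{\zeta^2}2+\zeta X-\frac1{k_0}\int_0^XV.\tag{3.2}$$

**2. Compactness.** By (2.5), $|s_\pm|\le1+o(1)$ on bounded subsets of $\mathbb C_+$. By (2.2), $\partial_xs_\pm=\mp2iks_\pm+O(|v|)$. Integrate this from the end $X=\pm R$ of the window. With $\eta=\operatorname{Im}\zeta$, and for large $n$, we get
$$|s_\pm(t,x,k)|\le2e^{-2\eta(R-|X|)}+C\eta^{-1/2}.\tag{3.3}$$
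Fix $\eta_0$ so large that $|s_\pm|\le\frac12$ at $X=0$, $\zeta=i\eta_0$. At this point $|a_+a_-|\le\frac43|a|\le C$, by (2.6).

By (2.7), the functions $\log|a_\pm(t,yt,k)|$ are, up to $o(1)$ on bounded sets, nonnegative harmonic functions of $\zeta\in\mathbb C_+$. We have just bounded their sum at $i\eta_0$. By the Poisson representation, they are bounded in $L^1$ on every bounded subset of $\mathbb C_+$. The same holds for $\log|a_\pm(0,0,k)|$. In addition, $|a(k)|\ge1-o(1)$.

Define
$$T_n(X,\zeta)=e^{-ik_0\ell X\sigma_3}\,T(t,x,k).$$
By (2.9), (3.2) and these bounds, $\log^+|T_n(0,\cdot)|$ is bounded in $L^1$ on bounded subsets of $\mathbb C_+$. By $\sigma_1$-reality, the same is true on bounded subsets of $\mathbb C$. This function is subharmonic on $|\zeta|<k_0\ell$, so it is locally uniformly bounded. By Montel's theorem, we may assume that $T_n(0,\cdot)$ converges to an entire function.

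The coefficients of the equation for $T_n$ in $X$ converge weakly in $L^2(I)$. Hence $T_n\to T_\infty$ locally uniformly on $\bar I\times\mathbb C$. The limit is entire in $\zeta$, is $\sigma_1$-real, has determinant one, and satisfies
$$\partial_XT_\infty=(i\zeta\sigma_3+\mathcal U)T_\infty,\qquad\mathcal U=\begin{pmatrix}-iV/k_0&P\\ \bar P&iV/k_0\end{pmatrix},\qquad P=\beta_+(k_0)U.\tag{3.4}$$

Passing to the limit in (2.9) gives, for $\zeta\in\mathbb C_+$,
$$\Psi:=T_\infty M_*=\begin{pmatrix}1&S_-\\ S_+&1\end{pmatrix}\begin{pmatrix}A_+e^{i\Omega}&0\\0&A_-e^{-i\Omega}\end{pmatrix},\tag{3.5}$$
where $A_\pm=\lim e^{\pm i\theta_n}a_\pm$ and $S_\pm=\lim e^{\pm2ik_0\ell X}s_\pm$. These functions satisfy
$$|A_\pm|\ge1,\qquad|S_\pm|\le1,\qquad A_+A_-(1-S_+S_-)=a(k_0).\tag{3.6}$$
Since $\Psi$ is entire, (3.5) and (3.6) extend to the closed upper half-plane. By (3.3), $S_\pm(X,i\eta)\to0$ as $\eta\to\infty$, for each $X\in I$.

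**3. A differential equation in $\zeta$.** Fix $X\in I$ and let
$$\mathcal N=(\partial_\zeta\Psi)\Psi^{-1}=(\partial_\zeta T_\infty)T_\infty^{-1}.$$
This matrix is entire, traceless and $\sigma_1$-real.

In $\mathbb C_+$, the functions $S_\pm$ are bounded, while $\log A_\pm$ and $(1-S_+S_-)^{-1}$ have nonnegative real part. By (3.5), Harnack's inequality and the Schwarz lemma, there is an integer $m$ such that
$$|\mathcal N(\zeta)|\le C(1+|\zeta|)^m|\operatorname{Im}\zeta|^{-m}.$$
By $\sigma_1$-reality this holds in both half-planes. Averaging the subharmonic function $\log^+|\mathcal N|$ over unit discs shows that $\mathcal N$ has polynomial growth. So $\mathcal N$ is a polynomial.

Along $\zeta=i\eta$, $\eta\to\infty$, we have $S_\pm\to0$, $\partial_\zeta S_\pm=O(1/\eta)$ and $\partial_\zeta\log A_\pm=O(1)$. Thus $\mathcal N=i\zeta\sigma_3+o(\eta)$ there. It follows that
$$\mathcal N=i\zeta\sigma_3+\mathcal N_0(X),$$
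where $\mathcal N_0$ has diagonal $iD(X)\sigma_3$ with $D$ real.

By (3.4), $\partial_X\mathcal N=i\sigma_3+[i\zeta\sigma_3+\mathcal U,\mathcal N]$. The terms of order $\zeta$ show that $\mathcal N_0$ and $\mathcal U$ have the same off-diagonal entries, so $P$ is absolutely continuous. The constant terms give
$$D'=1,\qquad P'=-2i(D+V/k_0)P.\tag{3.7}$$

**4. The amplitude.** Take $X=0$ and put $\alpha=P(0)$. Primes now denote $\partial_\zeta$. The equation $\Psi'=\mathcal N\Psi$ gives
$$A_+'/A_+=iD(0)+\alpha S_+,\qquad A_-'/A_-=-iD(0)+\bar\alpha S_-.$$
Hence $\frac d{d\eta}\log|A_\pm(i\eta)|\to\mp D(0)$. Since both $|A_\pm|\ge1$, we must have $D(0)=0$. The remaining equations are then
$$S_+'=-2i\zeta S_++\bar\alpha-\alpha S_+^2,\qquad S_-'=2i\zeta S_-+\alpha-\bar\alpha S_-^2 .$$

Let $\zeta$ lie in the closed first quadrant. Since $S_+$ is bounded, integration along the ray $\xi=\zeta+re^{i\pi/4}$ yields
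$$S_+(\zeta)=-e^{i\pi/4}\int_0^\infty e^{2i\zeta re^{i\pi/4}-r^2}\big(\bar\alpha-\alpha S_+(\xi)^2\big)\,dr .$$
The exponential is bounded by $e^{-\sqrt2r|\zeta|}$, and $|\xi|\ge|\zeta|$. We obtain first $S_+=O(|\zeta|^{-1})$, and then
$$S_+=\frac{\bar\alpha}{2i\zeta}+O(|\zeta|^{-2}).$$

For real $\zeta$, the quantity $|A_+|^2(1-|S_+|^2)$ equals the value of $|F_1|^2-|F_2|^2$ on the first column of $M_*$. This value is $1$, by Lemma 2.3(iii). Hence $|A_+(r)|\to1$ as $r\to+\infty$. Integrating $A_+'/A_+=\alpha S_+$ along the arc from $r$ to $ir$, we find
$$\log|A_+(ir)|\to\frac\pi4|\alpha|^2 .$$

The functions $\overline{A_-(-\bar\zeta)}$ and $\overline{S_-(-\bar\zeta)}$ satisfy the same equations as $A_+,S_+$, with $\alpha$ replaced by $-\alpha$. So $\log|A_-(ir)|$ has the same limit. By (3.6),
$$\frac\pi2|\alpha|^2=\log|a(k_0)|.$$
Now use (3.7), (3.1) and $|\beta_+(k_0)|^2=1+k_0^{-2}$. We conclude that
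$$U(X)=U(0)\exp\Big(-iX^2-\frac{2i}{k_0}\int_0^XV\Big),\qquad|U|^2=6k_0\mathcal A(y)^2.\tag{3.8}$$

**5. Conclusion.** Let $W_n=V+2\operatorname{Re}(Ue^{2ik_0\ell X})$. By weak convergence and the Riemann–Lebesgue lemma,
$$\int_IV_n^2=\int_I\big(V^2+2|U|^2\big)+\int_I(V_n-W_n)^2+o(1).$$
With (3.8), this gives the lower bound on $e_t(y)$. In the case of equality, $V=0$ and $V_n-W_n\to0$ in $L^2(I)$. Since $\Phi(t,x)=\Phi(t,yt)+2k_0\ell X-X^2+o(1)$ on $I$, this says that $d_{t_n}(y)\to0$. ∎

### End of the proof

**1. The lower bounds are equalities.** Fix $L$. By Fubini's theorem, $\int_{-\infty}^0e_t\le\int_{x<L\sqrt t}v^2$. For fixed $J$ and large $t$, the sets $\{x<L\sqrt t\},Z_1,\dots,Z_J$ are disjoint. Compare Propositions 3.2 and 3.3 with (3.1), using Fatou's lemma, and let $J\to N$. We obtain
$$\int_{-\infty}^0e_t\to\frac12\int_{-\infty}^0\mathcal A^2,\qquad\int_{Z_j}v^2\to\mathcal E(\kappa_j)\quad\text{for each }j.$$
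By dominated convergence, $(\frac12\mathcal A^2-e_t)_+\to0$ in $L^1$. Hence $e_t\to\frac12\mathcal A^2$ in $L^1(-\infty,0)$.

For every $\delta>0$ and large $t$, $\int_{x<0}v^2\ge\int_{-\infty}^{-\delta}e_t$. So $\limsup\int_{x>0}v^2\le\sum_j\mathcal E(\kappa_j)$, and Proposition 3.2 gives
$$\limsup_{t\to\infty}\Big\|v+\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j)\Big\|^2_{L^2(x>0)}\le\sum_{j>J}\mathcal E(\kappa_j).\tag{3.9}$$

**2. Construction of the phase.** Every sequence of times tending to infinity has a subsequence along which $e_t\to\frac12\mathcal A^2$ a.e. Along it, $d_t\to0$ a.e. Since $d_t\le2e_t+2\mathcal A^2$, it follows that $\int_{-\infty}^0d_t\to0$. By continuity of translations in $L^2$, this remains true if $\mathcal A(y)$ is replaced by $\mathcal A(x/t)$ in the definition of $d_t$.

Consider the disjoint windows $I_t(y_0-2iL/\sqrt t)$, $i=0,1,2,\dots$. Averaging over $y_0\in(-2L/\sqrt t,0)$, we find $y_0$ for which the sum of the squared $L^2$ errors on these windows tends to zero. The windows cover $\{x<-L\sqrt t\}$, and
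$$\int_{-L\sqrt t}^0v^2\le2\int_{-L/\sqrt t}^0e_t\to0.$$
We thus obtain a function $\vartheta(t,x)\in[0,2\pi]$, constant on consecutive intervals of length $2L\sqrt t$, such that
$$\big\|v-t^{-1/2}\mathcal A(x/t)\cos(\Phi+\vartheta)\big\|_{L^2(x<0)}\to0.\tag{3.10}$$

Mollify $\vartheta$ at scale $\sqrt{Lt}$. Then $|\partial_x^j\vartheta|\le C_j(Lt)^{-j/2}$. The function is changed only on a periodic set of density $L^{-1/2}$, whose period in the variable $x/t$ tends to zero. So the upper limit of the norm in (3.10) becomes $O(L^{-1/4})$. Letting $L$ grow slowly with $t$, we obtain (3.10) for a smooth $\vartheta$ with $t^{j/2}\|\partial_x^j\vartheta\|_{L^\infty}\to0$ for all $j\ge1$.

Set $\Theta(t,\xi)=\vartheta(t,-3t\xi^2)-\pi/4$ for $\xi>0$, and extend it as an odd function. This phase satisfies Definition 1.1. Now (1.7) follows from (2.1), (3.9) and (3.10). ∎

## 4. Proof of Theorems 1.2 and 1.4

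We use the product estimate
$$\|fg\|_{H^{s-1}}\le C\|f\|_{H^s}\|g\|,\qquad0\le s\le1,\tag{4.1}$$
which is dual to $H^s\cdot H^{1-s}\subset L^2$.

Let $\rho\in H^s$ be a radiation term, let $x_j(t)/t\to4\kappa_j^2$, and suppose $\sum\kappa_j^3<\infty$. Put
$$w_J=\mathcal K-\sum_{j=1}^JQ_{\kappa_j}(\cdot-x_j)+\rho .$$
The solitons separate, and $\|Q_{\kappa_j}\|_{H^1}^2\le C\kappa_j^3$. So $\limsup_t\|w_J-\mathcal K\|_{H^s}$ is bounded independently of $J$.

A direct computation gives $\mathcal M(K)=q_1$ and $\mathcal M(1-Q_\kappa)=q_\kappa(\cdot+\delta_\kappa)$, with $\delta_\kappa=(\operatorname{artanh}\kappa)/2\kappa$. We claim that
$$\mathcal M(w_J)=\mathcal M(\mathcal K)+\sum_{j=1}^Jq_{\kappa_j}(\cdot-x_j+\delta_{\kappa_j})+(\partial_x+2)\rho+o_{H^{s-1}}(1).\tag{4.2}$$
The error consists of $\rho^2$ and of products of two different terms among $\mathcal K-1$, the solitons and $\rho$. These products tend to zero in $L^2$, because the positions separate and $\|\rho\|_{L^2(x>0)}\to0$. To treat $\rho^2$, write $\rho=\rho_1+\rho_2$, where $\rho_1$ has amplitude in $C_c^\infty(\mathbb R\setminus\{0\})$ and $\rho_2$ is small in $H^s$. Then apply Lemma 2.2 and (4.1). This proves (4.2).

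Note also that $\rho\mapsto(\partial_x+2)\rho$ is a bijection between radiation terms, and multiplies the amplitude by $\sqrt{\xi^2+4}$.

**Proof of Theorem 1.4.** The statement is invariant under $q\mapsto\lambda^2q(\lambda^3t,\lambda x)$. So we may assume that $q_0$ is small in $H^{-1}$. By Lemma 2.1, $q=\mathcal M(1+v)$ for an $L^2$ solution $v$ of (1.3). By (4.1), $\mathcal M$ is Lipschitz from bounded subsets of $1+L^2$ to $H^{-1}$. Theorem 1.5 and (4.2) now give the case $\sigma=-1$.

Let $-1<\sigma\le0$, and let $\Pi_R$ be the projection onto frequencies $|\xi|>R$. The orbit is bounded in $H^\sigma$, and
$$\lim_{R\to\infty}\sup_t\|\Pi_Rq(t)\|_{H^\sigma}=0.\tag{4.3}$$
This follows from [KVZ], as we recall. Put $E_\eta(q)=\int|\hat q|^2(\xi^2+4\eta^2)^{-1}d\xi$. For all large $\eta$, that paper constructs a conserved quantity equal to $E_\eta\big(1+O(\sqrt{E_\eta/\eta})\big)$, and shows that $E_\eta(q(t))\le CE_\eta(q_0)$. For $\sigma<0$, integrate this inequality against $\eta^{2\sigma+1}d\eta$ over $\eta>R$. For $\sigma=0$, observe that $\|q\|^2-4\eta^2E_\eta(q)$ is conserved up to $O(\eta^{-3/2})$.

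The sums of solitons in (1.10) are bounded in $H^1$ as $t\to\infty$, uniformly in $J$. By the case $\sigma=-1$, the norms $\|(1-\Pi_R)\tilde\rho\|_{H^\sigma}$, which do not depend on $t$, are therefore bounded independently of $R$. Hence $\tilde\rho\in H^\sigma$.

It follows that the high frequencies of the remainder in (1.10) are small in $H^\sigma$, uniformly in $J$ and for large $t$. The low frequencies are controlled by the case $\sigma=-1$. ∎

**Proof of Theorem 1.2.** Apply Theorem 1.4 to $q=\mathcal M(w)$, with $\sigma=s-1$. We have $\mathcal L_{q_0}+1=(\partial+w_0)(-\partial+w_0)$, and $\exp\int_0^xw_0$ is square integrable exactly in the odd class. So the spectrum lies in $[-1,\infty)$, and $-1$ is an eigenvalue exactly in that class. The corresponding soliton $q_1(\cdot-x_0(t))$ equals $\mathcal M(\mathcal K)$.

Define $w_J$ with $\rho=(\partial_x+2)^{-1}\tilde\rho$, shifting the remaining positions by $\delta_{\kappa_j}$. By (4.2), the function $g=\mathcal M(w)-\mathcal M(w_J)$ satisfies
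$$\lim_{J\to N}\limsup_{t\to\infty}\|g\|_{H^{s-1}}=0.$$
Lemma 2.1 gives the same conclusion for $\|d\|$, where $d=w-w_J$.

Finally, $d'=g-2w_Jd-d^2$. This equation shows that $d\in H^s$: use $L^1\subset H^{s-1}$ if $s<\frac12$, and obtain first $d\in H^{1/4}\subset L^4$ if $s\ge\frac12$. By (4.1),
$$\|d\|_{H^s}\le C\big(\|g\|_{H^{s-1}}+\|d\|+\|d\|\,\|d\|_{H^s}\big).$$
The last term can be absorbed, and (1.7) follows. ∎

**Proof of Corollary 1.3.** Both $\rho$ and $\rho_x$ are radiation terms in $L^2$, so $\|\rho\|_{H^1(x>0)}\to0$ by Lemma 2.2. The same lemma and a density argument give $\|\rho\|_{L^\infty}\to0$. This proves (1.9).

Next, the terms of (1.10) are asymptotically orthogonal in $L^2$. Therefore
$$\|\mathcal M(w_0)\|^2=\frac{16}3\sum_j\kappa_j^3+\|(\partial_x+2)\rho\|^2,$$
where the sum includes $\kappa_0=1$ in the odd class. For $w^0$, the last term vanishes and there are no eigenvalue parameters beyond $\kappa_n^0$. The left side and the parameters $\kappa_1,\dots,\kappa_n$ depend continuously on $w_0$ in $H^1$. The second claim follows. ∎

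## Appendix A. Proof of Lemma 2.3

**1. A Herglotz representation.** For Schwartz $v$, the function $a(k)e^{\frac ik\int v}$ is the reciprocal of the transmission coefficient. By [DT], it has finitely many zeros, all simple, and it equals
$$\prod_j\frac{k-i\kappa_j}{k+i\kappa_j}\,\exp\Big(\frac1{\pi i}\int_{\mathbb R}\frac{\log|a(\xi)|}{\xi-k}\,d\xi\Big).$$
Here $\log|a(\xi)|$ is even and nonnegative. Eliminate $\int v$ by means of $a(i)=1$. For $k$ in the open first quadrant, we obtain
$$\frac{2ik}{1+k^2}\log a(k)=\int\frac{d\nu(\lambda)}{\lambda-k^2},\tag{A.1}$$
where $\nu$ is the positive measure given by
$$d\nu=\#\{j:\kappa_j>y\}\,d\mathcal E(y)\ \ \text{ for }\lambda=-y^2<0,\qquad d\nu=\frac4\pi\frac{\xi^2\log|a(\xi)|}{1+\xi^2}\,d\xi\ \ \text{ for }\lambda=\xi^2>0.\tag{A.2}$$
By (2.4), $\nu(\mathbb R)=\|v\|^2$.

For $v\in L^2$, take Schwartz functions $v_n\to v$ and a vague limit $\nu$ of their measures. Then (A.1) holds, and (2.4) again gives $\nu(\mathbb R)=\|v\|^2$. By Hurwitz's theorem, the first formula in (A.2) persists, with zeros counted by multiplicity.

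Suppose $a$ had a multiple zero. Then two distinct zeros for $v_n$ would converge to it. At these zeros the first Jost solutions give orthogonal eigenfunctions. They are bounded multiples of the second Jost solutions, so they decay exponentially, uniformly in $n$. They therefore converge in $L^2$ to the same nonzero function, a contradiction. This proves (i).

**2. Proof of (ii).** By (A.1),
$$\log|a(k)|=\operatorname{Im}\int\frac{1+k^2}{2k(\lambda-k^2)}\,d\nu(\lambda).$$
For $\lambda=\xi^2$ with $|\xi-k_0|<k_0/2$, subtract $\frac{1+\xi^2}{4\xi^2(\xi-k)}$ from the kernel. The subtracted terms give a nonnegative Poisson integral $h$. What remains is analytic and uniformly bounded for $|k-k_0|<k_0/3$, and real for real $k$. This proves (2.7). It also shows that the second formula in (A.2) gives the absolutely continuous part of $\nu$ on $(0,\infty)$.

**3. Proof of (iv).** It remains to show that the singular part $\nu^{\rm s}$ of $\nu$ on $[0,\infty)$ vanishes.

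By (2.6), $\log a-\log a_+-\log a_-$ has bounded imaginary part, as a function of $z=k^2\in\mathbb C_+$. By M. Riesz's theorem, it attains its boundary values in $L^2_{\rm loc}$. It is also $O(|\log|z||)$ as $z\to0$ along the imaginary axis. Insert this in (A.1). We see that $\nu^{\rm s}$, including a possible atom at $0$, is additive when $v$ is cut at a point into two pieces.

If $v$ has compact support, then $ke^{\frac ik\int v}a(k)$ is entire, and (A.1) gives $\nu^{\rm s}=0$. For general $v$, cutting at $\pm R$ therefore gives
$$\nu^{\rm s}(\mathbb R)\le\int_{|x|>R}v^2\longrightarrow0\qquad(R\to\infty).$$

**4. Proof of (iii).** The functions $a_\pm$ have nontangential limits a.e., by (A.1) for the truncated potentials. So do $s_\pm$, by (2.5). Let $\varpi_\pm=|a_\pm|^2-|b_\pm|^2$ denote the boundary values.

For the approximations $v_n$, we have $|1/a_\pm|^2+|s_\pm|^2=1$ on $(0,\infty)$. By (2.5) and (2.7), $1/a_\pm$ and $s_\pm$ are uniformly bounded near each $k_0>0$. They converge in $\mathbb C_+$, so their boundary values converge weakly. Hence $|1/a_\pm|^2+|s_\pm|^2\le1$ a.e. for $v$, that is, $\varpi_\pm\ge1$.

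On the other hand, $\varpi_+$ does not depend on $x$, since (2.2) preserves $|F_1|^2-|F_2|^2$ for real $k$. Also $\varpi_+\le|a_+(x,k)|^2$. Applying (2.8) to $v1_{(x,\infty)}$, we get
$$0\le\frac2\pi\int_0^\infty\frac{k^2}{1+k^2}\log\varpi_+\,dk\le\int_x^\infty v^2\longrightarrow0\qquad(x\to+\infty).$$
Thus $\varpi_+=1$ a.e., and likewise $\varpi_-=1$. Finally, by (2.5) and (2.6),
$$|a|^{-2}=\frac{(1-|s_+|^2)(1-|s_-|^2)}{|1-s_+s_-|^2}=\tau.\qquad∎$$

## Appendix B. Proof of Lemmas 2.1 and 2.2

**Proof of Lemma 2.1.** Write $g=g_0+g_1'$ with $\|g_0\|+\|g_1\|\le2\|g\|_{H^{-1}}$. The function $w-\tilde w$ solves
$$d'+2\tilde wd+d^2=g.$$
Let $I=\mathbb R$ if $\mathcal K=1$, and $I=(-\infty,z)$ if $\mathcal K=K(\cdot-z)$. On $I$, the operator
$$\mathcal Gh(x)=\int_{-\infty}^xe^{-2\int_y^x\tilde w}\,h(y)\,dy$$
has a kernel bounded by $C(R)e^{-(x-y)}$. It therefore maps $L^1+L^2$ to $L^2$. For small $g$, the contraction principle solves
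$$d=g_1+\mathcal G(g_0-2\tilde wg_1-d^2),\qquad\|d\|_{L^2(I)}\le C(R)\|g\|_{H^{-1}}.$$

The difference $\delta$ between this solution and $w-\tilde w$ satisfies $\delta'+(2+b)\delta=0$ with $b\in L^2(I)$. Nonzero solutions of this equation grow exponentially at $-\infty$, so $\delta=0$. On $(z,\infty)$, where $\tilde w+1\in L^2$, we argue in the same way from $+\infty$. The same construction with $\tilde w=1$ proves the last assertion. ∎

**Proof of Lemma 2.2.** Both sides of (2.1) are bounded in $L^2$ by $C\|\phi\|$, so we may assume $\phi\in C_c^\infty(\mathbb R\setminus\{0\})$. Then
$$\rho=\sqrt{2/\pi}\ \operatorname{Re}\int_0^\infty e^{i(x\xi+t\xi^3)}h_t(\xi)\,d\xi,\qquad h_t=\phi e^{i\Theta},$$
and $\partial_\xi^jh_t=o(t^{j/2})$ for $j\geq1$.

For $x/t$ outside a suitable compact subset of $(-\infty,0)$, two integrations by parts give the bound $Ct(t+|x|)^{-2}$. This is negligible in $L^2$ and in $L^\infty$.

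For $x=-12k^2t$ with $x/t$ in that compact set, put $\xi=2k+\zeta/\sqrt t$. The integral becomes
$$t^{-1/2}e^{i\Phi}\int e^{i(6k\zeta^2+\zeta^3/\sqrt t)}\,h_t(2k+\zeta/\sqrt t)\,d\zeta .$$
On the support of the integrand, the derivative of the phase has size comparable to $|\zeta|$. Two integrations by parts show that the region $|\zeta|>R$, smoothly cut off, contributes $O(1/R)$ to the last integral. For bounded $\zeta$ we have $h_t(2k+\zeta/\sqrt t)=h_t(2k)+o(1)$. The last integral is therefore $\sqrt{\pi/6k}\,e^{i\pi/4}h_t(2k)+o(1)$, uniformly in $k$. Both claims follow. ∎

## References

[BKV] R. Badreddine, R. Killip, M. Vişan, *Asymptotic stability of Benjamin–Ono multisolitons in $L^2(\mathbb R)$*, arXiv:2606.12951.

[BK] T. Buckmaster, H. Koch, *The Korteweg–de Vries equation at $H^{-1}$ regularity*, Ann. Inst. H. Poincaré C 32 (2015).

[C] X. Chen, *Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS*, arXiv:2608.02534.

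[DK] P. Deift, R. Killip, *On the absolutely continuous spectrum of one-dimensional Schrödinger operators with square summable potentials*, Comm. Math. Phys. 203 (1999).

[DT] P. Deift, E. Trubowitz, *Inverse scattering on the line*, Comm. Pure Appl. Math. 32 (1979).

[DZ] P. Deift, X. Zhou, *A steepest descent method for oscillatory Riemann–Hilbert problems. Asymptotics for the MKdV equation*, Ann. of Math. 137 (1993).

[ES] W. Eckhaus, P. Schuur, *The emergence of solitons of the Korteweg–de Vries equation from arbitrary initial conditions*, Math. Methods Appl. Sci. 5 (1983).

[ELS] B. Eichinger, M. Lukić, B. Simanek, *An approach to universality using Weyl m-functions*, arXiv:2108.01629.

[GG] L. Gassot, P. Gérard, *Infinite-order multisoliton solutions to the Benjamin–Ono equation and soliton resolution*, arXiv:2603.15419.

[GGM] L. Gassot, P. Gérard, P. D. Miller, *A proof of the soliton resolution conjecture for the Benjamin–Ono equation*, arXiv:2601.10488.

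[GSS] F. Gesztesy, W. Schweiger, B. Simon, *Commutation methods applied to the mKdV-equation*, Trans. Amer. Math. Soc. 324 (1991).

[Gr] H. Grosse, *Solitons of the modified KdV equation*, Lett. Math. Phys. 8 (1984).

[GT] K. Grunert, G. Teschl, *Long-time asymptotics for the Korteweg–de Vries equation via nonlinear steepest descent*, Math. Phys. Anal. Geom. 12 (2009).

[I] A. R. Its, *Asymptotics of solutions of the nonlinear Schrödinger equation and isomonodromic deformations of systems of linear differential equations*, Soviet Math. Dokl. 24 (1981).

[Ka] T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983).

[KS] R. Killip, B. Simon, *Sum rules and spectral measures of Schrödinger operators with $L^2$ potentials*, Ann. of Math. 170 (2009).

[KV1] R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).

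[KV2] R. Killip, M. Vişan, *Orbital stability of KdV multisolitons in $H^{-1}$*, Comm. Math. Phys. 389 (2022).

[KVZ] R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).

[KKL] F. Klaus, H. Koch, B. Liu, *Well-posedness for the KdV hierarchy*, arXiv:2309.12773.

[MV] F. Merle, L. Vega, *$L^2$ stability of solitons for KdV equation*, Int. Math. Res. Not. (2003).

[Mo] L. Molinet, *A note on ill posedness for the KdV equation*, Differential Integral Equations 24 (2011).

[Mu] C. Muñoz, *The Gardner equation and the stability of multi-kink solutions of the mKdV equation*, arXiv:1106.0648.

[ZXF] Z. Zhang, T. Xu, E. Fan, *Soliton resolution and asymptotic stability of $N$-soliton solutions for the defocusing mKdV equation with a non-vanishing background*, arXiv:2108.03650.

[Z] P. Zhidkov, *Korteweg–de Vries and nonlinear Schrödinger equations: qualitative theory*, Lecture Notes in Math. 1756, Springer, 2001.
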